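\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\allowdisplaybreaks

\title[Partial regularity for the nonlocal one-phase problem]{Partial regularity for the nonlocal one-phase problem with measurable kernels}
\author{Claude}
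\date{Autonomous unpublished manuscript}

\keywords{nonlocal, one-phase problem, free boundary, singular set, measurable kernel}
\subjclass[2020]{35R35, 47G20, 35B65, 49Q20}

\begin{abstract}
We study minimizers of the nonlocal one-phase problem for an arbitrary even kernel $K(h)\asymp|h|^{-n-2s}$. We prove that the free boundary has locally finite $\cH^{n-1}$ measure and is $C^{1,\alpha}$ outside a closed set of dimension strictly less than $n-2$. Bounds of this kind were known only for the fractional Laplacian, where they rest on a monotonicity formula. We also show that flat or Lipschitz free boundaries are $C^{1,\alpha}$, and that there are no singular points in the plane. No homogeneity or continuity of $K$ is assumed, and the estimates depend on $K$ only through its ellipticity constants.
\end{abstract}

\maketitle

\section{Introduction}

The nonlocal one-phase problem concerns nonnegative minimizers of
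\begin{align}
\label{eq:I}
\mathcal{I}_\Omega(u)=\iint_{(\Omega^c\times\Omega^c)^c}\big(u(x)-u(y)\big)^2K(x-y)\dd y\dd x+\big|\{u>0\}\cap\Omega\big|,
\end{align}
where $\Omega\subset\R^n$ is open, $n\ge2$, and $K$ is a measurable kernel such that, for some $s\in(0,1)$ and $0<\lambda\le\Lambda$,
\begin{align}
\label{eq:K}
\lambda|h|^{-n-2s}\le K(h)\le\Lambda|h|^{-n-2s},\qquad K(h)=K(-h).
\end{align}
Minimizers solve $Lu=0$ in $\{u>0\}\cap\Omega$, with
\begin{align*}
Lu(x)=2\,\text{p.v.}\int_{\R^n}\big(u(x)-u(x+h)\big)K(h)\dd h.
\end{align*}
As in the classical problem of Alt and Caffarelli \cite{AlCa81}, the main question is to describe the free boundary $\Gamma:=\partial\{u>0\}\cap\Omega$.

For the \emph{fractional Laplacian}, the problem was introduced in \cite{CRS10}. Flat free boundaries are $C^{1,\alpha}$ by \cite{DeRo12,DSS14}. By \cite{DeSa15,EKPSS21}, the positivity set has finite perimeter and the singular set has dimension at most $n-3$. These works use the Caffarelli--Silvestre extension, and the last two depend on the monotonicity formula that comes with it.

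For \emph{general kernels}, neither tool is available. Ros-Oton and Weidner proved in \cite{RoWe24b} that minimizers are $C^s$ and nondegenerate for all kernels \eqref{eq:K} (see also \cite{SnTe24}). In \cite{RoWe24a} they developed the boundary regularity theory for nonlocal equations with local Neumann conditions, such as
\begin{align}
\label{eq:linearized}
\left\{\begin{array}{rcll}
L((x_n)_+^{s-1}w)&=&f&\text{ in }\{x_n>0\}\cap B_1,\\
\partial_nw&=&0&\text{ on }\{x_n=0\}\cap B_1.
\end{array}\right.
\end{align}
This is, up to a change of variables, the linearization of the one-phase problem when $K$ is homogeneous. With it, they showed in \cite{RoWe24c} that flat free boundaries are $C^{1,\alpha}$ if $K$ is homogeneous and sufficiently H\"older continuous on the sphere. They deduced that the regular points form an open and dense subset of $\Gamma$, and that all points are regular if $n=2$ and $K\in C^2(\mathbb{S}^1)$. Higher regularity was studied in \cite{BRW25}.

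Two basic questions were left open. The first is the \emph{size of the singular set}. For $n\ge3$ and smooth homogeneous kernels, the results above do not exclude that $\cH^{n-1}(\Gamma)$ is infinite, or even that the singular set has dimension larger than $n-1$. The second is whether the free boundary is regular \emph{at any point} for the full class \eqref{eq:K}. In that class, half-space solutions are not explicit, there is no pointwise free boundary condition to linearize, and solutions of $Lu=0$ are in general no better than $C^{2s}$.

\subsection{Main results}

We answer both questions for all kernels \eqref{eq:K}. A constant is called \emph{universal} if it depends only on $n,s,\lambda,\Lambda$. Given $\alpha\in(0,1)$, we say that $z\in\Gamma$ is \emph{$r$-regular} if, after a rigid motion taking $z$ to the origin,
\begin{align*}
\{u>0\}\cap B_r=\{x_n>\psi(x')\}\cap B_r,\qquad\psi(0)=0,\quad\nabla\psi(0)=0,\quad[\nabla\psi]_{C^\alpha}\le r^{-\alpha}.
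\end{align*}
The \emph{singular set} $\Sigma$ consists of the points of $\Gamma$ that are not $r$-regular for any $r>0$. It is relatively closed, and $\Gamma\setminus\Sigma$ is a $C^{1,\alpha}$ hypersurface.

\begin{theorem}
\label{thm:main}
Let $n\ge2$, $s\in(0,1)$, and let $K$ satisfy \eqref{eq:K}. There are universal constants $\alpha,\kappa\in(0,1)$ and $C>0$ such that every minimizer $u$ of \eqref{eq:I} in $B_1$ has the following properties.
\begin{itemize}
\item[(i)] For every $r\in(0,\frac12)$, the points of $\Gamma\cap B_{1/2}$ that are not $r$-regular can be covered by at most $Cr^{-(n-2-\kappa)}$ balls of radius $r$. In particular,
\begin{align*}
\Sigma=\emptyset\quad\text{if }n=2,\qquad\qquad\dim_{\cH}\Sigma\le n-2-\kappa\quad\text{if }n\ge3.
\end{align*}
\item[(ii)] It holds $\cH^{n-1}(\Gamma\cap B_{1/2})\le C$. In particular, $\{u>0\}$ has locally finite perimeter in $B_1$.
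\end{itemize}
\end{theorem}

The notion of minimizer is recalled in Definition \ref{def:min}. Outside $B_1$, we only ask that $u\ge0$ and $u\in L^1_{2s}(\R^n)$.

Our second result is a criterion for regularity. It contains the statements ``flat implies $C^{1,\alpha}$'' and ``Lipschitz implies $C^{1,\alpha}$''.

\begin{theorem}
\label{thm:flat}
Let $K$ satisfy \eqref{eq:K}, and let $\alpha$ be as in Theorem \ref{thm:main}. For every $A\ge0$ there are $\eps,r>0$, depending only on $n,s,\lambda,\Lambda,A$, with the following property. Let $u$ be a minimizer in $B_1$ with $0\in\Gamma$, and assume that
\begin{align}
\label{eq:trapped}
\{x_n\le\psi(x')-\eps\}\cap B_1\ \subset\ \{u=0\}\cap B_1\ \subset\ \{x_n\le\psi(x')+\eps\}
\end{align}
for some $A$-Lipschitz function $\psi:\R^{n-1}\to\R$. Then the origin is $r$-regular.
\end{theorem}

We also obtain a classification of global minimizers in the plane.

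\begin{corollary}
\label{cor:2D}
Let $K$ satisfy \eqref{eq:K}, and let $u$ be a minimizer in $\R^2$ with $\Gamma\ne\emptyset$. Then $u$ is a nondecreasing function of $x\cdot\nu$ for some $\nu\in\mathbb{S}^1$.
\end{corollary}

\begin{remark}
The bound $n-2-\kappa$ is the counterpart of the Schoen--Simon--Almgren estimate \cite{SSA77} for anisotropic minimal surfaces, where a monotonicity formula is also missing. De Rosa, Neumayer, and Yu \cite{DNY26} recently obtained the same bound for local quasilinear one-phase problems. Their proof uses the known improvement of flatness for those problems and a $W^{2,2}$ estimate. Neither has an analog under \eqref{eq:K} in the existing literature.
\end{remark}

\begin{remark}
We do not know whether our dimension bound is optimal, and in particular whether singular points occur in $\R^3$. For the fractional Laplacian itself, the bound $n-3$ in \cite{EKPSS21} is better. Moreover, we only treat minimizers, and our exponent $\alpha$ is small. For the kernels considered in \cite{RoWe24c}, the flatness theorem proved there gives any $\alpha<s/2$ and also covers viscosity solutions.
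\end{remark}

\subsection{Strategy of the proof}

We do not linearize, and \eqref{eq:linearized} is not used. Its role is taken by the inequality
\begin{align}
\label{eq:cacc-intro}
2\iint w_-(x)w_+(y)\eta(x)^2K(x-y)\dd y\dd x\le\iint w_-(x)w_-(y)\big(\eta(x)-\eta(y)\big)^2K(x-y)\dd y\dd x,
\end{align}
which formally holds for each derivative $w=\partial_eu$, by testing the second variation with $w_-\eta$. The left side is \emph{linear} in $w_-$, and the right side is \emph{quadratic}. Hence, if $w_+$ has some mass and $w_-$ is small, a De Giorgi iteration shows that $w_-$ vanishes in a smaller ball. This produces a cone of directions of monotonicity, which opens up at a geometric rate as we zoom in. The left side of \eqref{eq:cacc-intro} also counts singularities: each ball of radius $r$ in which $u$ is far from one-dimensional contributes at least $cr^{n-2}$ to it, on average over $e$.

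The difficulty is that $u$ is not known to have derivatives, and that the energy cannot be differentiated along domain variations when $K$ is merely measurable. We deal with this in two steps. \emph{First}, we prove a $BV$ estimate for $u$ down to a small scale (Proposition \ref{prop:BV}). To do so, we perturb a closed loop of translates of $u$ all at once, by an $x$-dependent rotation of the loop. The volume terms then cancel exactly, and the energy cost is of second order without any derivative falling on $K$. \emph{Second}, we use this estimate to approximate $u$, at a polynomial rate, by solutions of semilinear equations for which \eqref{eq:cacc-intro} holds up to a lower order term (Proposition \ref{prop:approx}).

Several ingredients come from earlier work. Comparing a minimizer with its localized translates goes back, in the nonlocal setting, to \cite{SaVa13}. The interaction between positive and negative parts was turned into $BV$ estimates, by an absorption argument, in \cite{CSV19,CCS21}. It was applied to the planar one-phase problem in \cite{RoWe24c}, and it is the ``good term'' of the De Giorgi iteration in \cite{CCV11}. One-parameter families of solutions are used to build nonlocal calibrations in \cite{CEF24}. Enlarging the cone of monotonicity is an idea of Caffarelli \cite{Caf87}, and Lemma \ref{lemma:pos} is modeled on the almost positivity lemmas for obstacle problems (see \cite{CRS17}). The quotients $\partial_iu/\partial_nu$ are studied in \cite{BRW25} when $\Gamma$ is already $C^{2,\alpha}$. Finally, the gain $\kappa$ comes from a covering iteration of a familiar kind (compare \cite{DeFi14}).

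\subsection{Organization of the paper}

Section \ref{sec:prelim} contains the notation and the known results that we use. The $BV$ estimate is proved in Section \ref{sec:BV}, and the approximation result in Section \ref{sec:approx}. In Section \ref{sec:flat} we prove Theorem \ref{thm:flat}, and in Section \ref{sec:sing} we prove Theorem \ref{thm:main} and Corollary \ref{cor:2D}.

\section{Preliminaries}
\label{sec:prelim}

Unless stated otherwise, $C$ and $c$ denote positive universal constants. We write $w=w_+-w_-$ and $D_hw=w(\cdot+h)-w$. We fix a smooth radial mollifier $\varphi_\rho$, positive in $B_\rho$ and zero outside. We set
\begin{align*}
\cE(v,w)&=\iint_{\R^n\times\R^n}(v(x)-v(y))(w(x)-w(y))K(x-y)\dd y\dd x,\qquad\cE(w)=\cE(w,w),\\
X(w;U)&=\iint_{U\times U}w_+(x)w_-(y)K(x-y)\dd y\dd x=X(-w;U).
\end{align*}
Averages and tails are measured together by
\begin{align}
\label{eq:norm}
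\|w\|_{x,r}:=\int_{\R^n}\frac{r^{2s}|w(y)|}{(r+|x-y|)^{n+2s}}\dd y\le C\sum_{j\ge0}2^{-2sj}\fint_{B_{2^jr}(x)}|w|,
\end{align}
and $L^1_{2s}(\R^n)$ is the space of functions with $\|w\|_{0,1}<\infty$.

\subsection{Linear estimates}

We fix $\gamma\in(s,\min\{1,2s\})$, depending only on $s$.

\begin{lemma}
\label{lemma:linear}
Let $w\in L^1_{2s}(\R^n)$.
\begin{itemize}
\item[(i)] If $w\in L^\infty_{loc}(B_r(x))$ and $Lw=f$ in $B_r(x)$ in the sense of distributions, then
\begin{align*}
\|w\|_{L^\infty(B_{r/2}(x))}+r^\gamma[w]_{C^\gamma(B_{r/2}(x))}\le C\big(\|w\|_{x,r}+r^{2s}\|f\|_{L^\infty(B_r(x))}\big).
\end{align*}
\item[(ii)] If, in addition, $f=0$ and $w\ge0$ in $\R^n$, then $\|w\|_{x,r}\le Cw(x)$.
\item[(iii)] Let $B$ be a ball and $x\in\partial B$. If $w\in H^s(\R^n)$ vanishes outside $B$ and $Lw=0$ weakly in $B\cap B_r(x)$, then $|w(y)|\le C(|y-x|/r)^s\|w\|_{x,r}$ in $B_{r/2}(x)$.
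\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is \cite[Theorem 2.4.3]{FeRo24}, combined in the usual way with a truncation and the local boundedness estimate (see \cite{DKP16}). Part (ii) is the weak Harnack inequality \cite[Theorem 3.3.1]{FeRo24}, applied to mollifications of $w$.

For (iii), let $x=0$, $r=1$, $\|w\|_{0,1}=1$, and $B\subset\{y\cdot e>0\}$. By \cite[Theorem 1.4]{RoWe24b}, there is $U\in H^s_{loc}(\R^n)$ with $U\asymp(y\cdot e)_+^s$ and $LU=0$ in $\{y\cdot e>0\}$. The functions $w_\pm$ are subsolutions in $B_1$, so $|w|\le C$ in $B_{1/2}$. In $B\cap B_{1/4}$ we have $|L(w\1_{B_{1/2}})|\le C$ and $L(U\1_{B_1})\ge c$. Let $\chi\ge0$ be smooth, with $\chi=0$ in $B_{1/8}$ and $\chi=1$ outside $B_{1/4}$. The comparison principle in $B\cap B_{1/4}$ gives $|w|\1_{B_{1/2}}\le C_1\chi+C_2U\1_{B_1}$ for suitable universal $C_1,C_2$, and (iii) follows.
\end{proof}

\subsection{Minimizers}

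\begin{definition}
\label{def:min}
A nonnegative function $u\in H^s_{loc}(\Omega)\cap L^1_{2s}(\R^n)$ is a \emph{minimizer} in $\Omega$ if
\begin{align*}
\Delta_u(\zeta):=2\cE(u,\zeta)+\cE(\zeta)+\int_{\Omega}\big(\1_{\{u+\zeta>0\}}-\1_{\{u>0\}}\big)\ge0
\end{align*}
for all $\zeta\in H^s(\R^n)$ with compact support in $\Omega$.
\end{definition}

This is the notion of \cite{RoWe24b}, imposed on compactly contained subdomains. The function $r^{-s}u(z+r\,\cdot)$ is a minimizer for the kernel $r^{n+2s}K(r\,\cdot)$, which satisfies \eqref{eq:K} with the same constants. We use this rescaling, and rotations, freely. Since $\cE(\zeta_+,\zeta_-)=-2X(\zeta;\R^n)$, we have
\begin{align}
\label{eq:split}
\Delta_u(\zeta)=\Delta_u(\zeta_+)+\Delta_u(-\zeta_-)+4X(\zeta;\R^n),
\end{align}
and the three terms on the right are nonnegative.

Minimizers are continuous in $\Omega$ and solve $Lu=0$ weakly in $\{u>0\}\cap\Omega$ (see \cite[Section 4]{RoWe24b}). The only other fact we need about them is \cite[Theorem 1.5]{RoWe24b}: if $u$ is a minimizer in $B_1$ and $0\in\Gamma$, then
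\begin{align}
\label{eq:RW}
\|u\|_{C^s(B_{1/2})}\le C,\qquad\sup_{B_r}u\ge cr^s\quad\forall r\in(0,1).
\end{align}
We record some consequences, using the notation
\begin{align*}
d(x)=\dist(x,\Gamma),\qquad\omega_\ell(x)=\sup_{|h|\le\ell}|D_hu(x)|.
\end{align*}

\begin{lemma}
\label{lemma:basic}
There is a universal $\sigma\in(s,\gamma]$ such that every minimizer $u$ in $B_{4R}$ with $0\in\Gamma$ satisfies the following.
\begin{itemize}
\item[(i)] $[u]_{C^s(B_{2R})}\le C$, and $\|u-u(x)\|_{x,r}\le Cr^s$ for $x\in B_R$ and $r\le R$.
\item[(ii)] If $z\in\Gamma$ and $B_r(z)\subset B_{2R}$, then $u\ge cr^s$ in some ball of radius $cr$ contained in $B_r(z)$.
\item[(iii)] If $B_r(z)\subset B_R$ and $0<\ell\le r$, then
\begin{align*}
|\{d\le\ell\}\cap B_r(z)|\le C(\ell/r)^{\sigma-s}r^n,\qquad\fint_{B_r(z)}\omega_\ell\le C(\ell/r)^\sigma r^s.
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
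The H\"older bound and (ii) follow from \eqref{eq:RW}. Applying Lemma \ref{lemma:linear}(ii) in the ball given by (ii) for $z=0$ and $r=R$, we get $\|u\|_{0,R}\le CR^s$. Together with the H\"older bound, this gives (i).

By (ii), $\Gamma$ is porous. The standard count of dyadic cubes then yields a universal $\kappa_0>0$ with $|\{d\le\ell\}\cap B_r(z)|\le C(\ell/r)^{\kappa_0}r^n$. We choose $\sigma\in(s,\gamma]$ with $\sigma-s<\kappa_0$, so that $\fint_{B_r(z)}d^{s-\sigma}\le Cr^{s-\sigma}$. It remains to see that $\omega_\ell\le C\ell^\sigma d^{s-\sigma}$ in $B_R$. If $\ell\ge d(x)/2$, this is the H\"older bound. Otherwise, either $u\equiv0$ or $Lu=0$ in $B_{d(x)}(x)$, and we apply Lemma \ref{lemma:linear}(i) to $u-u(x)$.
\end{proof}

\subsection{An interpolation inequality}

The following lemma provides the small constant in our absorption arguments.

\begin{lemma}
\label{lemma:interp}
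Let $w\in L^1_{loc}(\R^n)$ and $0<\rho\le r$. Then
\begin{align*}
\int_{B_r}w_\pm\le\int_{B_{2r}}(w*\varphi_\rho)_\pm+Cr^{n/2}\rho^sX(w;B_{3r})^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
We have $\int_{B_r}w_\pm\le\int_{B_{2r}}w_\pm*\varphi_\rho$, and $w_\pm*\varphi_\rho=(w*\varphi_\rho)_\pm+m$ with $m=\min\{w_+*\varphi_\rho,w_-*\varphi_\rho\}$. Since $\varphi_\rho*\varphi_\rho\le C\rho^{2s}K$,
\begin{align*}
\int_{B_{2r}}m^2\le\int_{B_{2r}}(w_+*\varphi_\rho)(w_-*\varphi_\rho)\le C\rho^{2s}X(w;B_{3r}).
\end{align*}
We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\section{A \texorpdfstring{$BV$}{BV} estimate down to small scales}
\label{sec:BV}

In this section we improve the exponent $\sigma$ in Lemma \ref{lemma:basic}(iii) to $1$, up to an error caused by the exterior data.

\begin{proposition}
\label{prop:BV}
There is a universal $a\in(0,s)$ such that, if $u$ is a minimizer in $B_{4R}$ with $0\in\Gamma$ and $R\ge8$, then
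\begin{align}
\label{eq:BV1}
\fint_{B_r(z)}\omega_\ell&\le Cr^s\big(\ell/r+(r/R)^a\big)&&\text{if }B_r(z)\subset B_{R/2},\ 0<\ell\le r,\\
\label{eq:BV2}
\|D_hu\|_{0,1}&\le C\big(|h|+R^{-a}\big)&&\text{if }|h|\le1.
\end{align}
\end{proposition}

The main step is the following comparison argument.

\begin{lemma}
\label{lemma:loop}
Let $u$ be a minimizer in $B_{20}$ and $t\in(0,1]$. Set $\ell(x,y)=t\min\{1,|x-y|\}$ and $T=\sup_{|h|\le t}\|D_hu\|_{0,1}$. Then
\begin{align*}
\fint_{B_{t/2}}X(D_hu;B_6)\dd h\le C\iint_{B_{11}\times B_{11}}\frac{\omega_{\ell(x,y)}(x)\,\omega_{\ell(x,y)}(y)}{|x-y|^{n+2s}}\dd y\dd x+CT\int_{B_{11}}\omega_t.
\end{align*}
\end{lemma}

\begin{proof}
Let $\eta$ be a $\frac12$-Lipschitz function with $\eta=1$ in $B_7$ and $\eta=0$ outside $B_9$. For $|h|\le t$ and $\theta\in\R/2\pi\mathbb{Z}$, define
\begin{align*}
u_\theta(x)=u\big(x+\tfrac12h\cos\theta\big),\qquad\zeta_\theta(x)=u_{\theta+\pi\eta(x)}(x)-u_\theta(x).
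\end{align*}
Each $u_\theta$ is a minimizer in $B_{19}$. The maps $x\mapsto x+\frac12h\cos(\theta+\pi\eta(x))$ are uniformly bi-Lipschitz, because $\pi/4<1$. Thus the functions $\zeta_\theta$, which vanish outside $B_9$, are bounded in $H^s(\R^n)\cap L^\infty(\R^n)$ uniformly in $\theta$. This justifies the use of Fubini's theorem below. In $B_7$ we have $\zeta_\theta(x)=-(D_{h\cos\theta}u)(x-\frac12h\cos\theta)$. Hence, by \eqref{eq:split},
\begin{align}
\label{eq:loop1}
4\int_0^{2\pi}X(D_{h\cos\theta}u;B_6)\dd\theta\le\int_0^{2\pi}\Delta_{u_\theta}(\zeta_\theta)\dd\theta.
\end{align}

On the right side we integrate first in $\theta$. For fixed $x$, the function $\theta\mapsto(u_\theta+\zeta_\theta)(x)$ is a rotation of $\theta\mapsto u_\theta(x)$, so the volume terms cancel. For fixed $x,y$, not both outside $B_9$, put $f(\theta)=u_\theta(x)$, $g(\theta)=u_\theta(y)$, and $\vartheta=\pi(\eta(x)-\eta(y))$. Since $f$ and $g$ are even, $\int f(\theta+\vartheta)g(\theta)\dd\theta=\int f(\theta)g(\theta+\vartheta)\dd\theta$. Therefore
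\begin{align*}
\int_0^{2\pi}&\Big[\big(f(\theta+\pi\eta(x))-g(\theta+\pi\eta(y))\big)^2-\big(f(\theta)-g(\theta)\big)^2\Big]\dd\theta\\
&=2\int_0^{2\pi}\big(f(\theta)-f(\theta+\vartheta)\big)g(\theta)\dd\theta=\int_0^{2\pi}\big(f(\theta+\vartheta)-f(\theta)\big)\big(g(\theta+\vartheta)-g(\theta)\big)\dd\theta.
\end{align*}
So the right side of \eqref{eq:loop1} is at most
\begin{align*}
\int_0^{2\pi}\iint|D_{h'}u_\theta(x)|\,|D_{h'}u_\theta(y)|K(x-y)\dd y\dd x\dd\theta,\qquad h'=\tfrac12h\big(\cos(\theta+\vartheta)-\cos\theta\big).
\end{align*}
Note that $|h'|\le\ell(x,y)$. The pairs $x,y\in B_{10}$ give the first term in the statement, after translating both variables by $\frac12h\cos\theta$. Among the other pairs, only those with $x\in B_9$ and $y\notin B_{10}$, or vice versa, contribute. In the first case $h'$ does not depend on $y$, so the integral in $y$ is at most $CT$. The second case is symmetric, and we obtain the second term.

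Finally, we average \eqref{eq:loop1} over $h\in B_t$ and keep on the left only the angles with $\cos\theta\ge\frac12$.
\end{proof}

Next, we bound oscillations by averages of differences.

\begin{lemma}
\label{lemma:osc}
Let $u$ be a minimizer in $B_{4R}$ with $0\in\Gamma$. Then, for $x\in B_R$ and $0<\ell\le R/4$,
\begin{align*}
\omega_\ell(x)\le C\fint_{B_{\ell/2}}\|D_hu\|_{x,\ell}\dd h.
\end{align*}
\end{lemma}

\begin{proof}
Let $P(h)=\|D_hu\|_{x,\ell}$. Then $P(h)\le P(h')+CP(h-h')$ whenever $|h'|\le\ell$. Averaging over $h'\in B_{\ell/4}$ gives $P(h)\le C\fint_{B_{\ell/2}}P$ for $|h|\le\ell/4$, and hence also for $|h|\le\ell$. It thus suffices to show that $\omega_\ell(x)\le C\sup_{|h|\le\ell}P(h)$.

If $d(x)\ge2\ell$ and $|h|\le\ell$, then in $B_\ell(x)$ either $D_hu\equiv0$ or $LD_hu=0$. So $|D_hu(x)|\le CP(h)$ by Lemma \ref{lemma:linear}(i). If $d(x)<2\ell$, take $z\in\Gamma\cap B_{2\ell}(x)$. By Lemma \ref{lemma:basic}(i)--(ii), there is $|h|\le\ell$ with $D_hu\ge c\ell^s$ in $B_{c\ell}(z)$. Then $P(h)\ge c\ell^s\ge c\,\omega_\ell(x)$.
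\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:BV}]
Let $\sigma'=(s+\sigma)/2$, $a=s(\sigma-\sigma')$, and $\tau>0$. For $B_r(z)\subset B_R$ and $t\in(0,1]$, put
\begin{align*}
q=\frac r{R-|z|},\qquad m(z,r,t)=r^{-s}\fint_{B_r(z)}\omega_{tr},\qquad G(q,t)=t+(\tau+q^a)t^{\sigma'}.
\end{align*}
By Lemma \ref{lemma:basic}(iii) we have $m\le Ct^\sigma$, so $M:=\sup_{z,r,t}m(z,r,t)/G(q,t)$ is finite. We claim that, for every $\eps\in(0,1)$,
\begin{align}
\label{eq:absorb}
M\le C\eps^{-1}+C\eps^s(M+1).
\end{align}

Fix $z,r,t$ and write $G=G(q,t)$. If $t\le q^s$ or $q\ge\frac1{100}$, then $m\le Ct^\sigma\le Cq^at^{\sigma'}\le CG$. If $t\ge\eps$, then $m\le CG/\eps$. So we may assume that $q<\frac1{100}$ and $q^s<t<\eps$. We translate and rescale so that $B_r(z)$ becomes $B_1$; the image of $B_R$ then contains $B_{1/q}$. The definition of $M$ and the inequalities $a<\sigma'<1$ give
\begin{align}
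\label{eq:small-scales}
\int_{B_{11}}\omega_{\rho t}\le CMG\rho^{\sigma'},\qquad\fint_{B_\rho(x)}\omega_{\rho t}&\le CMG\rho^s&&\text{for }\rho\le1,\ x\in B_{11},\\
\label{eq:large-scales}
\fint_{B_\rho}\omega_t&\le MG\rho^s&&\text{for }1\le\rho\le1/q.
\end{align}
By Lemma \ref{lemma:basic}(i), the complement of $B_{1/q}$ contributes at most $Cq^{2s}\|u-u(0)\|_{0,1/q}\le Cq^s\le CG$ to $\|D_hu\|_{0,1}$ when $|h|\le t$. With \eqref{eq:large-scales}, this shows that $T\le C(M+1)G$, where $T$ is as in Lemma \ref{lemma:loop}.

In the double integral of that lemma, the pairs with $\rho/2<|x-y|\le\rho\le1$ contribute at most $CM^2G^2\rho^{\sigma'-s}$, by \eqref{eq:small-scales}. The pairs with $|x-y|>1$ contribute at most $CM^2G^2$. Since $\sigma'>s$, we can sum over dyadic $\rho$, and we obtain
\begin{align*}
\fint_{B_{t/2}}X(D_hu;B_6)\dd h\le C(M+1)^2G^2.
\end{align*}
The H\"older bound for $u$ gives $|D_hu*\varphi_\eps|\le Ct/\eps$ in $B_4$. Hence, by Lemma \ref{lemma:interp},
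\begin{align*}
\fint_{B_{t/2}}\int_{B_2}|D_hu|\dd x\dd h\le Ct/\eps+C\eps^s(M+1)G.
\end{align*}
Integrating Lemma \ref{lemma:osc} over $B_1$, we find
\begin{align*}
\int_{B_1}\omega_t\le C\fint_{B_{t/2}}\int_{B_2}|D_hu|\dd x\dd h+Ct^{2s}T\le\big(C\eps^{-1}+C\eps^s(M+1)\big)G.
\end{align*}
This proves \eqref{eq:absorb}.

Taking $\eps$ small and universal, we get $M\le C$. Letting $\tau\to0$ gives \eqref{eq:BV1}. For \eqref{eq:BV2}, we apply \eqref{eq:BV1} in the balls $B_{2^j}\subset B_{R/2}$ and Lemma \ref{lemma:basic}(i) outside them:
\begin{align*}
\|D_hu\|_{0,1}\le C\sum_{j\ge0}2^{-sj}\big(2^{-j}|h|+2^{aj}R^{-a}\big)+CR^{-s}\le C(|h|+R^{-a}).
\end{align*}
\end{proof}

\section{Approximation by stable solutions}
\label{sec:approx}

We now replace $u$ by a nearby function whose derivatives satisfy a version of \eqref{eq:cacc-intro}. Given $\mu\ge0$, we write $w\in\mathcal{S}_\mu(B_r)$ if $w\in L^1_{2s}(\R^n)\cap L^\infty_{loc}(B_r)$ and
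\begin{align}
\label{eq:cacc}
\begin{split}
2\iint w_-(x)w_+(y)&\eta(x)^2K(x-y)\dd y\dd x\\
&\le\iint w_-(x)w_-(y)\big(\eta(x)-\eta(y)\big)^2K(x-y)\dd y\dd x+\mu\int w_-\eta^2
\end{split}
\end{align}
for all Lipschitz functions $\eta$ with compact support in $B_r$.

\begin{proposition}
\label{prop:approx}
There are universal $R_0\ge1$ and $b>0$ with the following property. If $u$ is a minimizer in $B_{4R}$ with $0\in\Gamma$ and $R\ge R_0$, then there is $v\in W^{1,1}(\R^n)\cap C^1(B_1)$ such that
\begin{itemize}
\item[(i)] $\|u-v\|_{L^\infty(B_1)}\le CR^{-b}$;
\item[(ii)] $\fint_{B_r(x)}|\nabla v|\le Cr^{s-1}$ for all $x\in B_{1/2}$ and $r>0$;
\item[(iii)] $\partial_ev\in\mathcal{S}_{C|e|}(B_1)$ and $X(\partial_ev;B_{1/4})\le C|e|^2$ for all $e\in\R^n$.
\end{itemize}
\end{proposition}

\begin{proof}
We write $\delta=R^{-a}$, $\delta_1=\delta^{(\sigma-s)/2}$, $\beta=s/2$, and $p(x)=\min\{1,\dist(x,\partial B_1)\}$.

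\medskip
\emph{Step 1: Smoothing the data.} By Lemma \ref{lemma:basic}(ii), there is a universal $N\ge5$ such that, if $R\ge R_0:=8N$, the set $\{u>0\}\cap B_N\setminus B_2$ contains a ball $B^*$ of radius one. Take $\chi\in C_c^\infty(B_{3N};[0,1])$ with $\chi=1$ in $B_{2N}$, and set
\begin{align*}
\bar u=\chi u,\qquad f(x)=2\int_{\R^n}(1-\chi(y))u(y)K(x-y)\dd y\quad\text{for }x\in B_{N+1}.
\end{align*}
Then $|f|\le C$, and for $\zeta$ supported in $B_N$,
\begin{align*}
\Delta_u(\zeta)=J(\bar u+\zeta)-J(\bar u),\qquad\text{where }\ J(w):=\cE(w)-2\int_{B_N}fw+|\{w>0\}\cap B_N|.
\end{align*}
Let $g=\bar u*\varphi_\delta$ and $f_\delta=f*\varphi_\delta$. By \eqref{eq:BV2}, in $B_N$ we have $|D_hf|\le C\|D_h((1-\chi)u)\|_{0,1}\le C\delta$ for $|h|\le\delta$. Hence
\begin{align}
\label{eq:f}
|f_\delta-f|\le C\delta,\qquad|\nabla f_\delta|\le C\qquad\text{in }B_N.
\end{align}
Moreover, $\|g\|_{C^s(\R^n)}\le C$ and $|\nabla g|\le C(1+\omega_\delta/\delta)\1_{B_{3N+1}}\le C\delta^{s-1}$. Using \eqref{eq:BV1} for $\delta\le r\le1$, we deduce
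\begin{align}
\label{eq:g}
\int_{B_r(x)}|\nabla g|\le C\min\{r^{n+s-1},1\}\qquad\forall x\in\R^n,\ r>0.
\end{align}
By Lemma \ref{lemma:basic}, $\|D_h\bar u\|_{L^2}^2\le C\min\{|h|,1\}^{s+\sigma}$, and so $\|D_h(g-\bar u)\|_{L^2}^2\le C\min\{|h|,\delta\}^{s+\sigma}$. Also, in $B_N$ we have $\{u>0\}\subset\{g>0\}\subset\{u>0\}\cup\{d\le\delta\}$. With Lemma \ref{lemma:basic}(iii), it follows that
\begin{align}
\label{eq:Jg}
\|\bar u\|_{H^s(\R^n)}\le C,\qquad\|g-\bar u\|_{H^s(\R^n)}\le C\delta_1,\qquad J(g)\le J(\bar u)+C\delta_1.
\end{align}

Let $F$ be smooth and nondecreasing, with $F=0$ in $(-\infty,0]$ and $F=1$ in $[1,\infty)$, and let $F_\eps=F(\cdot/\eps)$. By the direct method, there is a minimizer $v_\eps$ of
\begin{align*}
\cE(w)+\int_{B_1}\big(F_\eps(w)-2f_\delta w\big)\qquad\text{among }w\in H^s(\R^n)\text{ with }w=g\text{ outside }B_1.
\end{align*}

\medskip
\emph{Step 2: H\"older estimates.} We claim that, uniformly in $\eps$,
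\begin{align}
\label{eq:holder}
\|v_\eps\|_{H^s(\R^n)}+\|v_\eps\|_{C^\beta(\R^n)}\le C,\qquad[v_\eps]_{C^s(B_{p(x)/2}(x))}\le Cp(x)^{\beta-s}\quad\forall x\in B_1.
\end{align}
Let $r\le1$, and let $\psi\in H^s(\R^n)$ vanish outside $B_1\cap B_r(x)$. By the Poincar\'e inequality, $\|\psi\|_{L^1}\le Cr^{n/2+s}\cE(\psi)^{1/2}$. Comparing $v_\eps$ with $v_\eps+t\psi$, using $0\le F_\eps\le1$, and optimizing in $t$, we get $|\cE(v_\eps,\psi)|\le Cr^{n/2}\cE(\psi)^{1/2}$. The same bound holds for the translates of $\bar u$ by vectors in $B_\delta$, and hence for their average $g$. So $\xi:=v_\eps-g$ satisfies
\begin{align}
\label{eq:quasi}
|\cE(\xi,\psi)|\le Cr^{n/2}\cE(\psi)^{1/2}.
\end{align}
The choice $\psi=\xi$ gives $\|\xi\|_{H^s(\R^n)}\le C$.

Let $\tilde\xi$ be the $L$-harmonic replacement of $\xi$ in $B_1\cap B_r(x)$. For $\psi=\xi-\tilde\xi$ we have $\cE(\psi)=\cE(\xi,\psi)$, so \eqref{eq:quasi} gives $\|\xi-\tilde\xi\|_{L^1}\le Cr^{n+s}$. Put $\Phi(x,r)=\inf_{k\in\R}\|\xi-k\|_{x,r}$. We apply parts (iii) and (i) of Lemma \ref{lemma:linear} to $\tilde\xi$. Since $\gamma<2s$, we obtain for $\theta\in(0,1)$
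\begin{align*}
\|\xi\|_{x,\theta r}&\le C\theta^s\|\xi\|_{x,r}+C\theta^{-n}r^s&&\text{if }x\in\partial B_1,\ r\le1,\\
\Phi(x,\theta r)&\le C\theta^\gamma\Phi(x,r)+C\theta^{-n}r^s&&\text{if }x\in B_1,\ r\le p(x).
\end{align*}
We iterate with a small universal $\theta$, recalling that $\beta<s<\gamma$. The first inequality gives $\|\xi\|_{x,r}\le Cr^\beta$ for $x\in\partial B_1$, and hence $\|\xi\|_{x,p(x)}\le Cp(x)^\beta$ for $x\in B_1$. The second then gives $\Phi(x,r)\le Cr^sp(x)^{\beta-s}$ for $r\le p(x)$. By Campanato's theorem, $[\xi]_{C^s(B_{p(x)/2}(x))}\le Cp(x)^{\beta-s}$ and $|\xi(x)|\le Cp(x)^\beta$. This implies \eqref{eq:holder}.

\medskip
\emph{Step 3: Proof of} (i). Along a sequence $\eps\to0$, the functions $v_\eps$ converge to some $v_0$, uniformly and weakly in $H^s(\R^n)$. We compare $v_\eps$ with $g$ and use that $F_\eps(g)\le\1_{\{g>0\}}$ and $\liminf F_\eps(v_\eps)\ge\1_{\{v_0>0\}}$. By \eqref{eq:f} and \eqref{eq:Jg}, this gives $J(v_0)\le J(g)+C\delta\le J(\bar u)+C\delta_1$.

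Take $\chi_1\in C_c^\infty(B_2;[0,1])$ with $\chi_1=1$ in $B_1$, and let $\zeta=\chi_1(v_0-\bar u)$. Then $\bar u+\zeta=v_0+(1-\chi_1)(\bar u-g)$. Outside $B_1$ this is a convex combination of $\bar u$ and $g=v_0$, so $\{\bar u+\zeta>0\}\subset\{v_0>0\}$. By \eqref{eq:Jg} we get $\Delta_u(\zeta)\le C\delta_1$. By \eqref{eq:split}, also $\Delta_u(\pm\zeta_\pm)\le C\delta_1$.

Let $\psi\ge0$ be a fixed bump function supported in $B^*$. Since $u>0$ and $Lu=0$ in $B^*$, for every $t\in\R$,
\begin{align*}
0\le\Delta_u(\pm\zeta_\pm+t\psi)\le C\delta_1\pm2t\cE(\zeta_\pm,\psi)+t^2\cE(\psi).
\end{align*}
Thus $|\cE(\zeta_\pm,\psi)|\le C\delta_1^{1/2}$. On the other hand, the supports are disjoint, so
\begin{align*}
|\cE(\zeta_\pm,\psi)|=2\iint\zeta_\pm(x)\psi(y)K(x-y)\dd y\dd x\ge c\|\zeta_\pm\|_{L^1}.
\end{align*}
Hence $\|v_0-u\|_{L^1(B_1)}\le C\delta_1^{1/2}$. Interpolating with the $C^\beta$ bound, $\|v_0-u\|_{L^\infty(B_1)}\le CR^{-b}$ for a universal $b>0$. We now fix $\eps$ so small that $v:=v_\eps$ satisfies (i).

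\medskip
\emph{Step 4: Differentiability of $v$.} In this step, $C'$ may depend on $\eps$ and $R$. We have
\begin{align}
\label{eq:EL}
Lv=f_\delta-\tfrac12F_\eps'(v)\qquad\text{in }B_1.
\end{align}
For $0<|h|\le1$, let $Q_h$ be the supremum over $x\in\R^n$ of $|h|^{-1}(p(x)+|h|)^{1-\beta}|D_hv(x)|$. It is finite. Let $\theta\in(0,\frac18)$. If $p(x)\le|h|/\theta$ or $x\notin B_1$, the expression is at most $C'\theta^{\beta-1}$, by \eqref{eq:holder} and because $g$ is Lipschitz.

Let now $x\in B_1$ with $p:=p(x)>|h|/\theta$. By \eqref{eq:EL}, $|LD_hv|\le C'(Q_h+1)|h|p^{\beta-1}$ in $B_{p/2}(x)$. The average of $p(\cdot)^{\beta-1}$ over any ball of radius $\rho$ is at most $C\min\{\rho,1\}^{\beta-1}$, so $\|D_hv\|_{x,p/2}\le CQ_h|h|p^{\beta-1}$. By Lemma \ref{lemma:linear}(i),
\begin{align*}
|D_hv(y)-D_hv(x)|\le C'\theta^\gamma(Q_h+1)|h|p^{\beta-1}\qquad\text{if }|y-x|\le\theta p.
\end{align*}
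We sum over $y=x+jh$ for $0\le j<k:=\lfloor\theta p/|h|\rfloor$, and use $|D_{kh}v(x)|\le C(k|h|)^\beta$. This gives $|D_hv(x)|\le\big(C\theta^{\beta-1}+C'\theta^\gamma(Q_h+1)\big)|h|p^{\beta-1}$.

Altogether, $Q_h\le C'\theta^{\beta-1}+C'\theta^\gamma(Q_h+1)$. For $\theta$ small, we get $Q_h\le C'$ independently of $h$. As $v$ has compact support, it follows that $v\in W^{1,1}(\R^n)$ and
\begin{align}
\label{eq:qual}
|\nabla v(x)|\le C'p(x)^{\beta-1}.
\end{align}

\medskip
\emph{Step 5: The inequality \eqref{eq:cacc}.} Let $w=\partial_ev$. Differentiating \eqref{eq:EL} in the sense of distributions,
\begin{align*}
Lw+\tfrac12F_\eps''(v)w=\partial_ef_\delta\qquad\text{in }B_1.
\end{align*}
By Lemma \ref{lemma:linear}(i), $w\in C^\gamma_{loc}(B_1)\subset H^s_{loc}(B_1)$. So $v\in C^1(B_1)$, and we can test this equation with $w_-\eta^2$. We add the second variation inequality $\cE(w_-\eta)+\frac12\int F_\eps''(v)w_-^2\eta^2\ge0$. The terms with $F_\eps''$ cancel, and \eqref{eq:f} gives
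\begin{align*}
-\cE(w_+,w_-\eta^2)\le\cE(w_-\eta)-\cE(w_-,w_-\eta^2)+C|e|\int w_-\eta^2.
\end{align*}
Expanding the energies, this is exactly \eqref{eq:cacc} with $\mu=C|e|$.

\medskip
\emph{Step 6: Proof of} (ii) \emph{and} (iii). Let $H(x,r)=r^{s-1}(r+p(x))^{\beta-s}$ and
\begin{align*}
M=\sup\Big\{H(x,r)^{-1}\fint_{B_r(x)}|\nabla v|\ :\ x\in B_1,\ r\le p(x)/10\Big\}.
\end{align*}
By \eqref{eq:qual}, $M<\infty$. If $x\in B_1$ and $r>p(x)/10$, a Whitney covering of $B_1$ gives
\begin{align*}
\int_{B_r(x)\cap B_1}|\nabla v|\le CM\int_{B_{Cr}(x)\cap B_1}p^{\beta-1}\le CMr^{n+\beta-1}.
\end{align*}
Using \eqref{eq:g} outside $B_1$, we conclude that
\begin{align}
\label{eq:morrey}
\fint_{B_r(x)}|\nabla v|\le C(M+1)H(x,r)\qquad\forall x\in B_1,\ r>0.
\end{align}

Fix $x\in B_1$, $r\le p(x)/10$, and $|e|=1$. Write $H=H(x,r)$ and $w=\partial_ev$, and note that $H\ge c$. Take $\eta$ supported in $B_{4r}(x)$, with $\eta=1$ in $B_{3r}(x)$ and $|\nabla\eta|\le C/r$. For $y\in B_{4r}(x)$ and $j\in\mathbb{Z}$ we have $H(y,2^jr)\le C2^{j(s-1)}H$. Hence \eqref{eq:morrey} yields
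\begin{align*}
\int|w(y')|\big(\eta(y)-\eta(y')\big)^2K(y-y')\dd y'\le C(M+1)r^{-2s}H\sum_{j\in\mathbb{Z}}\min\{1,4^j\}2^{-j(1+s)}.
\end{align*}
The series converges. By \eqref{eq:cacc} and \eqref{eq:morrey},
\begin{align}
\label{eq:Xv}
X(w;B_{3r}(x))\le C(M+1)^2r^{n-2s}H^2.
\end{align}
By \eqref{eq:holder}, $|w*\varphi_{\theta r}|\le C\theta^{s-1}H$ in $B_{2r}(x)$ for $\theta\in(0,1)$. Lemma \ref{lemma:interp} and \eqref{eq:Xv} then give
\begin{align*}
\fint_{B_r(x)}|w|\le\big(C\theta^{s-1}+C\theta^s(M+1)\big)H.
\end{align*}
We sum over $e=e_1,\dots,e_n$, take the supremum, and choose $\theta$ small. Thus $M\le C$, and (ii) follows from \eqref{eq:morrey}. Repeating the proof of \eqref{eq:Xv} with a cutoff between $B_{1/4}$ and $B_{1/2}$ gives $X(w;B_{1/4})\le C$.
\end{proof}

\section{Regularity of flat and Lipschitz free boundaries}
\label{sec:flat}

We measure the distance from $u$ to a monotone function of one variable by
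\begin{align*}
\Theta(z,r)=\Theta_u(z,r):=r^{-s}\min_{\nu\in\mathbb{S}^{n-1}}\ \sup\big\{u(x)-u(y)\ :\ x,y\in B_r(z),\ (y-x)\cdot\nu\ge0\big\}.
\end{align*}
This quantity is scale invariant and continuous under uniform convergence. Moreover,
\begin{align}
\label{eq:Theta-mon}
\Theta(z',r')\le(r/r')^s\Theta(z,r)\qquad\text{if }B_{r'}(z')\subset B_r(z).
\end{align}

\subsection{A positivity lemma}

\begin{lemma}
\label{lemma:pos}
For every $A\ge1$ there is $\eps_1>0$, depending only on $n,s,\lambda,\Lambda,A$, such that the following holds. Let $w\in\mathcal{S}_\mu(B_r)$ satisfy
\begin{gather}
\label{eq:pos1}
\fint_{B_r}w_+\ge A^{-1}r^{s-1},\qquad\int_{B_\rho(x)\cap B_r}w_-\le A\rho^{n+s-1}\quad\forall x\in B_r,\ \rho>0,\\
\label{eq:pos2}
r^{1-s}\|w_-\|_{0,r}+\mu r^{1+s}\le\eps_1.
\end{gather}
Then $w\ge0$ in $B_{r/2}$.
\end{lemma}

\begin{proof}
Here constants may depend on $A$. Replacing $w$ by $r^{1-s}w(r\,\cdot)$ and $\mu$ by $\mu r^{1+s}$, we assume $r=1$. Let $r_j=\frac12+2^{-j-1}$ and $m_j=\int_{B_{r_j}}w_-$, so that $m_0\le C_0\eps_1$. Take cutoffs $\eta_j$ equal to $1$ in $B_{r_{j+1}}$, vanishing outside $B_{(r_j+r_{j+1})/2}$, with $|\nabla\eta_j|\le C2^j$. By \eqref{eq:pos1}, the left side of \eqref{eq:cacc} is at least $c\int w_-\eta_j^2$.

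For the right side, \eqref{eq:pos1} gives for $x\in B_1$ and any $\rho>0$
\begin{align*}
\int_{B_{r_j}}w_-(y)|x-y|^{2-n-2s}\dd y\le C\rho^{1-s}+\rho^{2-n-2s}m_j.
\end{align*}
Optimizing in $\rho$, this is at most $Cm_j^\vartheta$ with $\vartheta=\frac{1-s}{n+s-1}$. So the pairs $x,y\in B_{r_j}$ contribute at most $C4^jm_j^{1+\vartheta}$. In the other pairs that contribute, one point lies in the support of $\eta_j$ and the other outside $B_{r_j}$. This support is at distance at least $c2^{-i}$ from $B_{r_i}\setminus B_{r_{i+1}}$ for $i<j$, and at least $\frac18$ from $\R^n\setminus B_1$. Therefore
\begin{align}
\label{eq:DG}
c\int w_-\eta_j^2\le C4^jm_j^{1+\vartheta}+C\Big(\eps_1+\sum_{i<j}2^{i(n+2s)}m_i\Big)\int w_-\eta_j^2.
\end{align}

Fix $Q\ge2^{n+3}$ with $Q^\vartheta\ge4$, and assume that $m_i\le C_0\eps_1Q^{-i}$ for $i\le j$. The bracket in \eqref{eq:DG} is then at most $C\eps_1$, so the last term can be absorbed if $\eps_1$ is small. Thus
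\begin{align*}
m_{j+1}\le C4^jm_j^{1+\vartheta}\le C(C_0\eps_1)^{1+\vartheta}Q^{-j}\le C_0\eps_1Q^{-j-1}
\end{align*}
for $\eps_1$ small, independently of $j$. By induction, $m_j\to0$.
\end{proof}

\subsection{Opening the cone of monotonicity}

Let $\cC=\{h\in\R^n:h_n\ge|h'|/2\}$.

\begin{proposition}
\label{prop:cone}
There are universal $\eps_0,\alpha_0\in(0,s)$ and $R_1\ge R_0$ such that the following holds. Let $u$ be a minimizer in $B_{4R}$ with $0\in\Gamma$ and $R\ge R_1$, and assume that
\begin{align}
\label{eq:almost-mon}
u(y)\ge u(x)-\eps_0\qquad\forall x,y\in B_1\text{ with }y-x\in\cC.
\end{align}
Then $\Theta(0,r)\le Cr^{\alpha_0}$ for all $r\in[R^{-b},1]$.
\end{proposition}

\begin{proof}
Let $v$ be given by Proposition \ref{prop:approx}. By Lemma \ref{lemma:basic}(i)--(ii), $\inf_{k\in\R}\fint_{B_r}|u-k|\ge cr^s$ for $r\le1$. If $r\ge R^{-b}$, then $|u-v|\le CR^{-b(1-s)}r^s$ in $B_1$. So, for $R_1$ large, the Poincar\'e inequality gives
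\begin{align}
\label{eq:mass}
\fint_{B_r}|\nabla v|\ge cr^{s-1}\qquad\forall r\in[R^{-b},1].
\end{align}

\medskip
\emph{Step 1.} We claim that, for a universal $r_0\in(0,\frac1{12})$,
\begin{align}
\label{eq:lip}
|\partial_iv|\le\partial_nv\quad\text{in }B_{r_0/2},\qquad i=1,\dots,n-1.
\end{align}
Let $\eps'=\eps_0+2\|u-v\|_{L^\infty(B_1)}$, which we may assume to be at most one. Let $e\in\cC$ be a unit vector and $\rho\le\frac1{12}$. By \eqref{eq:almost-mon}, $D_{te}(v*\varphi_\rho)\ge-\eps'$ in $B_{1/6}$ for $t\in(0,\rho]$. Also, the second derivatives of $v*\varphi_\rho$ are bounded by $C\rho^{-2}$ in $B_{1/2}$. Taylor's formula with $t=\rho\sqrt{\eps'}$ gives $\partial_ev*\varphi_\rho\ge-C\sqrt{\eps'}/\rho$ in $B_{1/6}$. Since $e_n\pm2e_i\in\cC$, Lemma \ref{lemma:interp} and Proposition \ref{prop:approx}(iii) yield
\begin{align*}
\int_{B_{1/12}}Z\le C\frac{\sqrt{\eps'}}\rho+C\rho^s,\qquad\text{where }\ Z:=\sum_{i<n}\sum_\pm(\partial_nv\pm2\partial_iv)_-.
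\end{align*}
Thus $\int_{B_{1/12}}Z$ is as small as we like if we choose first $\rho$, and then $\eps_0$ and $1/R_1$, small.

Let $w=\partial_nv\pm\partial_iv$. Since $2|\partial_jv|\le\partial_nv+Z$ for all $j<n$, we have $w_-\le Z$ and $|\nabla v|\le C(w_++Z)$. Assume $R^{-b}\le r_0$. By \eqref{eq:mass} and Proposition \ref{prop:approx}(ii),
\begin{align*}
\fint_{B_{r_0}}w_+\ge cr_0^{s-1}-Cr_0^{-n}\int_{B_{1/12}}Z,\qquad r_0^{1-s}\|w_-\|_{0,r_0}\le Cr_0^{1+s}+r_0^{1-s-n}\int_{B_{1/12}}Z.
\end{align*}
So \eqref{eq:pos1} holds in $B_{r_0}$, with a universal $A$ independent of $r_0$, once $\int_{B_{1/12}}Z$ is small in terms of $r_0$. Here $\mu\le C$, so \eqref{eq:pos2} holds if we choose first $r_0$ and then $\int_{B_{1/12}}Z$ small. Lemma \ref{lemma:pos} gives \eqref{eq:lip}. The constants $r_0$ and $\eps_0$ are now fixed.

\medskip
\emph{Step 2.} Fix $i<n$. Let $\tau\in(0,\frac14)$ and $r_1\in(0,r_0/2)$ be chosen below, and put $\rho_k=2^{-k}r_1$ and $\ell_k=2(1-\tau)^k$. We construct nested intervals $[a_k,a_k+\ell_k]$ such that
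\begin{align}
\label{eq:ratio}
a_k\partial_nv\le\partial_iv\le(a_k+\ell_k)\partial_nv\qquad\text{in }B_{\rho_k},
\end{align}
for as long as $\rho_k\ge R^{-b}$. For $k=0$ we take $a_0=-1$, by \eqref{eq:lip}.

Assume that the intervals are given up to $k$. The functions $\partial_iv-a_k\partial_nv$ and $(a_k+\ell_k)\partial_nv-\partial_iv$ add up to $\ell_k\partial_nv$. Suppose that the first has the larger integral over $B_{\rho_k}$; the other case is symmetric. Let
\begin{align*}
w=\ell_k^{-1}(\partial_iv-a_k\partial_nv)-\tau\partial_nv.
\end{align*}
Then $w=\partial_ev$ with $|e|\le C/\ell_k$, so $w\in\mathcal{S}_\mu(B_1)$ with $\mu\le C/\ell_k$. By \eqref{eq:mass} and \eqref{eq:lip}, $\fint_{B_{\rho_k}}w_+\ge\frac14\fint_{B_{\rho_k}}\partial_nv\ge c\rho_k^{s-1}$. Since the intervals are nested, $a_k-a_{k'}\le\ell_{k'}-\ell_k$ for $k'\le k$. Hence \eqref{eq:ratio} and \eqref{eq:lip} imply
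\begin{align*}
w_-\le\big(\tau+(1-\tau)^{-j}-1\big)\partial_nv\qquad\text{in }B_{2^j\rho_k}\cap B_{r_0/2},\quad j\ge0.
\end{align*}
The case $j=0$ and Proposition \ref{prop:approx}(ii) show that \eqref{eq:pos1} holds in $B_{\rho_k}$, with a universal $A$ independent of $\tau$ and $r_1$. Outside $B_{r_0/2}$ we use $|w|\le C|\nabla v|/\ell_k$. By \eqref{eq:norm} and Proposition \ref{prop:approx}(ii),
\begin{align*}
\rho_k^{1-s}\|w_-\|_{0,\rho_k}+\mu\rho_k^{1+s}\le C\sum_{j\ge0}\big(\tau+(1-\tau)^{-j}-1\big)2^{-j(1+s)}+C\frac{\rho_k^{1+s}}{\ell_k}\le C\tau+Cr_1^{1+s}.
\end{align*}
We fix $\tau$ and $r_1$ so that this is at most $\eps_1$. By Lemma \ref{lemma:pos}, $w\ge0$ in $B_{\rho_{k+1}}$. This is \eqref{eq:ratio} for $k+1$, with $a_{k+1}=a_k+\tau\ell_k$.

\medskip
\emph{Step 3.} Since $\Theta(0,r)\le C$, we only need to consider $r\ge R^{-b}$ below a small universal constant. Let $\alpha'=-\log_2(1-\tau)\in(0,1)$. By Step 2, there is $\bar e\in\R^n$ with $\bar e_n=1$ and
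\begin{align*}
|\nabla v-\bar e\,\partial_nv|\le C_1r^{\alpha'}\partial_nv\qquad\text{in }B_{2r}.
\end{align*}
Let $x,y\in B_r$ with $(y-x)\cdot\bar e\ge0$, and put $y'=y+2C_1r^{1+\alpha'}e_n\in B_{2r}$. Then $(y'-x)\cdot\nabla v\ge0$ in $B_{2r}$, so $v(y')\ge v(x)$. Consequently,
\begin{align*}
u(x)-u(y)\le CR^{-b}+|u(y')-u(y)|\le Cr+Cr^{s(1+\alpha')}.
\end{align*}
The result follows with $\alpha_0=\min\{1-s,s\alpha'\}$.
\end{proof}

\subsection{Iteration}

\begin{proposition}
\label{prop:epsreg}
There are universal $\eps_*,\alpha,c_*\in(0,1)$ and $R_*\ge1$ such that the following holds. Let $u$ be a minimizer in $B_{R_*r}(z)$, with $z\in\Gamma$ and $\Theta(z,r)\le\eps_*$. Then $z$ is $c_*r$-regular, and
\begin{align}
\label{eq:decay}
\Theta(z',\rho)\le C(\rho/r)^{s\alpha}\qquad\forall z'\in\Gamma\cap B_{r/2}(z),\ \rho\le r/2.
\end{align}
\end{proposition}

\begin{proof}
Fix $\theta\in(0,1)$ with $C\theta^{\alpha_0}\le\eps_0$, where $C$ is the constant in Proposition \ref{prop:cone}. Enlarge $R_1$ so that $R_1^{-b}\le\theta$. Set $\eps_*=\eps_0/2$ and $R_*=2R_1+1$, and rescale so that $r=2$.

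Let $z'\in\Gamma\cap B_1(z)$. By \eqref{eq:Theta-mon}, $\Theta(z',1)\le\eps_0$. If $\Theta(z',\theta^k)\le\eps_0$, then a rotation of $\theta^{-ks}u(z'+\theta^k\,\cdot)$ satisfies the assumptions of Proposition \ref{prop:cone} with $R=R_1\theta^{-k}$. Using its conclusion at the radii $\theta$ and $\theta^{kb}$, we get
\begin{align*}
\Theta(z',\theta^{k+1})\le\eps_0,\qquad\Theta(z',\theta^{k(1+b)})\le C\theta^{kb\alpha_0}.
\end{align*}
By induction, both hold for every $k\ge0$. With \eqref{eq:Theta-mon}, this proves \eqref{eq:decay} for $s\alpha=b\alpha_0/(1+b)$.

It remains to translate \eqref{eq:decay} into information on $\Gamma$. Let $\nu=\nu(z',\rho)$ attain the minimum in $\Theta(z',\rho)$, and let $t=C_2\rho^\alpha$ with $C_2$ large and universal. We claim that, for $\rho\le c$,
\begin{align}
\label{eq:strip}
u>0\ \text{ in }B_{\rho/2}(z')\cap\{(x-z')\cdot\nu>t\rho\},\qquad u=0\ \text{ in }B_{\rho/2}(z')\cap\{(x-z')\cdot\nu<-t\rho\}.
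\end{align}
We may assume $z'=0$ and $t\le\frac18$. By Lemma \ref{lemma:basic}(ii) and \eqref{eq:decay}, every ball of radius $t\rho$ centered on $\Gamma\cap B_{\rho/2}$ contains a point where $u>\Theta(0,\rho)\rho^s$. Applied at the origin, this gives the first claim, by the definition of $\Theta$. Since $u(0)=0$, we have $u\le\Theta(0,\rho)\rho^s$ in $B_\rho\cap\{x\cdot\nu\le0\}$. So the second set in \eqref{eq:strip} does not meet $\Gamma$, and $u$ is either zero or positive throughout it. If it were positive, Lemma \ref{lemma:linear}(ii) in $B_{\rho/8}(-\rho\nu/4)$ and Lemma \ref{lemma:basic}(ii) would give $u(-\rho\nu/4)\ge c\rho^s$. This contradicts \eqref{eq:decay} for small $\rho$, and \eqref{eq:strip} follows.

The conclusion is now standard (see \cite[Chapter 8]{Vel23}). Comparing \eqref{eq:strip} at consecutive dyadic scales, $\nu(z',\rho)$ converges to some $\nu(z')$ at rate $C\rho^\alpha$. Comparing it at two nearby points, $|\nu(z')-\nu(z'')|\le C|z'-z''|^\alpha$. In particular, at every point of $\Gamma$ near $z$, the set $\{u>0\}$ has interior and exterior cones of universal size with axis $\nu(z)$. Hence, in a ball of universal radius around $z$, it is the epigraph of a differentiable function with normal $\nu(\cdot)\in C^\alpha$.
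\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Assume first that $A\le\frac12$. We claim that, if $\eps$ is small enough, then $\eps^{-s/2}u(\sqrt\eps\,\cdot)$ satisfies \eqref{eq:almost-mon}. Otherwise, there are $\eps_j\to0$ and such rescalings $u_j$, with kernels $K_j$, that violate \eqref{eq:almost-mon}. By Lemma \ref{lemma:basic}(i), a subsequence converges locally uniformly and in $L^1_{2s}(\R^n)$ to some $u_\infty\ge0$ with $[u_\infty]_{C^s(\R^n)}\le C$. We may also assume that $|h|^{n+2s}K_j$ converges weakly-$*$, which defines an operator $L_\infty$ in the class \eqref{eq:K}. For $\phi\in C_c^\infty(\R^n)$, we have $L_j\phi\to L_\infty\phi$ pointwise, and $|L_j\phi|\le C_\phi(1+|x|)^{-n-2s}$. By \eqref{eq:trapped}, there is therefore an open epigraph $U$ of a $\frac12$-Lipschitz function such that
\begin{align*}
L_\infty u_\infty=0\quad\text{in }U,\qquad u_\infty=0\quad\text{in }\R^n\setminus U.
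\end{align*}

Let $h\in\cC$, so that $U+h\subset U$. The function $w=D_hu_\infty$ is bounded, solves $L_\infty w=0$ in $U$, and is nonnegative outside $U$. Suppose that $m:=-\inf w>0$. For $x\in U$ and $\rho=\dist(x,\partial U)$, the complement of $U$ fills a fixed portion of $B_{2\rho}(x)$. So Lemma \ref{lemma:linear}(ii) gives $w(x)+m\ge c\|w+m\|_{x,\rho}\ge cm$, contradicting the definition of $m$. Hence $D_hu_\infty\ge0$ for all $h\in\cC$. By uniform convergence, $u_j$ satisfies \eqref{eq:almost-mon} for large $j$. This contradiction proves the claim.

We now apply Proposition \ref{prop:cone} with $4R=\eps^{-1/2}$. If $\theta$ and then $\eps$ are small and universal, we get $\Theta(0,\theta\sqrt\eps)\le\eps_*$, and Proposition \ref{prop:epsreg} gives the result.

If $A>\frac12$, let $Tx=(x',2Ax_n)$. Then $u\circ T$ is a minimizer in $B_{1/(2A)}$ for the kernel $2A\,K\circ T$, whose ellipticity constants also depend on $A$. By the previous case, $\{u>0\}$ is a $C^{1,\tilde\alpha}$ epigraph near the origin, with $\tilde\alpha$ and all bounds depending on $A$. At a smaller scale, $u$ thus satisfies \eqref{eq:trapped} with $\psi=0$ after a rotation. Applying the previous case once more gives the universal exponent $\alpha$.
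\end{proof}

\section{The size of the singular set}
\label{sec:sing}

We first show that, in a ball where Proposition \ref{prop:epsreg} does not apply, derivatives of $v$ change sign by a definite amount.

\begin{lemma}
\label{lemma:bad}
For every $C_0>0$ there is $c_0>0$, depending only on $C_0$ and universal constants, such that the following holds. If $[u]_{C^s(B_r(z))}\le C_0$, $\Theta_u(z,r)>\eps_*$, and $v\in W^{1,1}(B_r(z))$ satisfies $|u-v|\le c_0r^s$ in $B_r(z)$, then
\begin{align*}
r^{-n-2s}\int_{\mathbb{S}^{n-1}}\Big(\int_{B_r(z)}(\partial_ev)_+\Big)\Big(\int_{B_r(z)}(\partial_ev)_-\Big)\dd e\ge c_0r^{n-2}.
\end{align*}
\end{lemma}

\begin{proof}
We may assume $B_r(z)=B_1$ and $u(0)=0$. Suppose that $u_j,v_j$ violate the statement for $c_0=1/j$. Along a subsequence, both converge uniformly to some $u_\infty$ with $\Theta_{u_\infty}(0,1)\ge\eps_*$, and the integrand tends to zero for a.e.\ $e$. For each such $e$, the distribution $\partial_eu_\infty$ has a sign in $B_1$. So the closed convex cone $\mathcal{K}=\{e\in\R^n:\partial_eu_\infty\ge0\text{ in }B_1\}$ satisfies $\mathcal{K}\cup(-\mathcal{K})=\R^n$. Such a cone contains a closed half-space. Hence $\Theta_{u_\infty}(0,1)=0$, a contradiction.
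\end{proof}

Since $X(\partial_ev;B_{1/4})$ is bounded, there can only be few such balls.

\begin{lemma}
\label{lemma:cover}
There are a universal integer $m\ge2$ and a universal $R_2\ge R_0$ such that the following holds with $\kappa=1/m$. Let $u$ be a minimizer in $B_{32R_2\rho}(z)$ with $z\in\Gamma$. Let $S\subset\Gamma\cap B_\rho(z)$ satisfy
\begin{align*}
\Theta(z',2^{-k}\rho)>\eps_*\qquad\forall z'\in S,\ k=1,\dots,m.
\end{align*}
Then, for some $k\in\{1,\dots,m\}$, the set $S$ is covered by at most $2^{k(n-2-\kappa)}$ balls of radius $2^{-k}\rho$ centered in $S$.
\end{lemma}

\begin{proof}
We assume $z=0$ and $\rho=\frac18$, and take $v$ from Proposition \ref{prop:approx} with $R=R_2$. Let $r_k=2^{-k}\rho$, and let $\{z_{k,i}\}_{i\le N_k}$ be a maximal $r_k$-separated subset of $S$. The balls $B_{k,i}=B_{r_k}(z_{k,i})\subset B_{1/4}$ cover $S$ and have bounded overlap for each $k$. Hence
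\begin{align*}
\sum_{k=1}^m\sum_{i=1}^{N_k}r_k^{-n-2s}\1_{B_{k,i}}(x)\1_{B_{k,i}}(y)\le C\sum_{k\,:\,2r_k\ge|x-y|}r_k^{-n-2s}\le CK(x-y).
\end{align*}
If $R_2$ is large in terms of $m$, then Lemma \ref{lemma:bad} applies in every $B_{k,i}$, by Proposition \ref{prop:approx}(i). Summing over $k$ and $i$,
\begin{align*}
\sum_{k=1}^mN_k2^{-k(n-2)}\le C\int_{\mathbb{S}^{n-1}}X(\partial_ev;B_{1/4})\dd e\le C_3,
\end{align*}
where $C_3$ is universal and does not depend on $m$ or $R_2$. We choose $m\ge\max\{2,2C_3\}$, and then $R_2$. For some $k\le m$ we get $N_k\le\frac122^{k(n-2)}\le2^{k(n-2-\kappa)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a universal $\rho_0>0$ with $\max\{32R_2,R_*\}\rho_0\le\frac12$. For $r\le\rho_0$, let
\begin{align*}
S_r=\big\{z\in\Gamma\cap B_{1/2}\ :\ \Theta(z,\rho)>\eps_*\ \ \forall\rho\in[r,\rho_0]\big\}.
\end{align*}
By Proposition \ref{prop:epsreg}, every point of $(\Gamma\cap B_{1/2})\setminus S_r$ is $c_*r$-regular.

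We cover $S_r$ by at most $C$ balls of radius $\rho_0$ centered in $S_r$. Whenever a ball $B_\rho(z)$ of the cover has $\rho\ge2^mr$, we replace it by the balls that Lemma \ref{lemma:cover} provides for $S=S_r\cap B_\rho(z)$. This operation does not increase the sum of the radii raised to the power $n-2-\kappa$. After finitely many steps, all radii lie in $[r,2^mr)$. Hence
\begin{align}
\label{eq:Sr}
S_r\text{ is covered by at most }Cr^{-(n-2-\kappa)}\text{ balls of radius }r.
\end{align}
This proves the covering estimate in (i) for radii at most $c_*\rho_0$, and for larger radii it is trivial. If $n=2$, the number in \eqref{eq:Sr} is less than one for a small universal $r$, so $S_r=\emptyset$. The statements on $\Sigma$ follow by applying this in every ball contained in $B_1$.

For (ii), let $\rho_j=2^{-j}\rho_0$. By \eqref{eq:Sr}, the set $S_{\rho_j}\setminus S_{\rho_{j+1}}$ is covered by at most $C\rho_j^{-(n-2-\kappa)}$ balls of radius $c_*\rho_{j+1}$ centered in it. The centers are $c_*\rho_{j+1}$-regular, so the $\cH^{n-1}$ measure of $\Gamma$ in each ball is at most $C\rho_j^{n-1}$. In the same way, $\cH^{n-1}((\Gamma\cap B_{1/2})\setminus S_{\rho_0})\le C$. Finally, $\bigcap_jS_{\rho_j}$ is $\cH^{n-1}$-negligible by \eqref{eq:Sr}. Therefore
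\begin{align*}
\cH^{n-1}(\Gamma\cap B_{1/2})\le C+C\sum_{j\ge0}\rho_j^{1+\kappa}\le C.
\end{align*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2D}]
Assume $0\in\Gamma$. We have just seen that $S_r=\emptyset$ for a universal $r$ when $n=2$. Applying this to $R^{-s}u(R\,\cdot)$ with $R\to\infty$, we find radii $\rho_j\to\infty$ with $\Theta(0,\rho_j)\le\eps_*$. By \eqref{eq:decay}, $\Theta(0,\rho)=0$ for all $\rho>0$. Thus $u$ is a nondecreasing function of $x\cdot\nu_\rho$ in $B_\rho$ for some $\nu_\rho\in\mathbb{S}^1$. We take for $\nu$ any limit point of $\nu_\rho$ as $\rho\to\infty$.
\end{proof}

\begin{thebibliography}{EKPSS21}

\bibitem[AlCa81]{AlCa81} H. W. Alt, L. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981), 105--144.

\bibitem[BRW25]{BRW25} B. Barrios, X. Ros-Oton, M. Weidner, \emph{Higher regularity in nonlocal free boundary problems}, arXiv:2507.20581.

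\bibitem[CCS21]{CCS21} X. Cabr\'e, E. Cinti, J. Serra, \emph{Stable solutions to the fractional Allen--Cahn equation in the nonlocal perimeter regime}, arXiv preprint (2021).

\bibitem[CEF24]{CEF24} X. Cabr\'e, I. U. Erneta, J.-C. Felipe-Navarro, \emph{A Weierstrass extremal field theory for the fractional Laplacian}, Adv. Calc. Var. 17 (2024).

\bibitem[Caf87]{Caf87} L. Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries. Part I: Lipschitz free boundaries are $C^{1,\alpha}$}, Rev. Mat. Iberoam. 3 (1987), 139--162.

\bibitem[CCV11]{CCV11} L. Caffarelli, C. H. Chan, A. Vasseur, \emph{Regularity theory for parabolic nonlinear integral operators}, J. Amer. Math. Soc. 24 (2011), 849--869.

\bibitem[CRS10]{CRS10} L. Caffarelli, J.-M. Roquejoffre, Y. Sire, \emph{Variational problems with free boundaries for the fractional Laplacian}, J. Eur. Math. Soc. 12 (2010), 1151--1179.

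\bibitem[CRS17]{CRS17} L. Caffarelli, X. Ros-Oton, J. Serra, \emph{Obstacle problems for integro-differential operators: regularity of solutions and free boundaries}, Invent. Math. 208 (2017), 1155--1211.

\bibitem[CSV19]{CSV19} E. Cinti, J. Serra, E. Valdinoci, \emph{Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. 112 (2019), 447--504.

\bibitem[DeFi14]{DeFi14} G. De Philippis, A. Figalli, \emph{A note on the dimension of the singular set in free interface problems}, arXiv:1405.7827.

\bibitem[DNY26]{DNY26} A. De Rosa, R. Neumayer, H. Yu, \emph{Singular set estimates in quasilinear Alt--Caffarelli problems}, arXiv:2610.34986.

\bibitem[DeRo12]{DeRo12} D. De Silva, J.-M. Roquejoffre, \emph{Regularity in a one-phase free boundary problem for the fractional Laplacian}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012), 335--367.

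\bibitem[DeSa15]{DeSa15} D. De Silva, O. Savin, \emph{Regularity of Lipschitz free boundaries for the thin one-phase problem}, J. Eur. Math. Soc. 17 (2015), 1293--1326.

\bibitem[DSS14]{DSS14} D. De Silva, O. Savin, Y. Sire, \emph{A one-phase problem for the fractional Laplacian: regularity of flat free boundaries}, Bull. Inst. Math. Acad. Sin. (N.S.) 9 (2014), 111--145.

\bibitem[DKP16]{DKP16} A. Di Castro, T. Kuusi, G. Palatucci, \emph{Local behavior of fractional $p$-minimizers}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1279--1299.

\bibitem[EKPSS21]{EKPSS21} M. Engelstein, A. Kauranen, M. Prats, G. Sakellaris, Y. Sire, \emph{Minimizers for the thin one-phase free boundary problem}, Comm. Pure Appl. Math. 74 (2021), 1971--2022.

\bibitem[FeRo24]{FeRo24} X. Fern\'andez-Real, X. Ros-Oton, \emph{Integro-Differential Elliptic Equations}, Progress in Mathematics 350, Birkh\"auser, 2024.

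\bibitem[RoWe24a]{RoWe24a} X. Ros-Oton, M. Weidner, \emph{Regularity for nonlocal equations with local Neumann boundary conditions}, arXiv:2403.17723.

\bibitem[RoWe24b]{RoWe24b} X. Ros-Oton, M. Weidner, \emph{Optimal regularity for nonlocal elliptic equations and free boundary problems}, arXiv:2403.07793.

\bibitem[RoWe24c]{RoWe24c} X. Ros-Oton, M. Weidner, \emph{Improvement of flatness for nonlocal free boundary problems}, arXiv:2404.15975.

\bibitem[SaVa13]{SaVa13} O. Savin, E. Valdinoci, \emph{Regularity of nonlocal minimal cones in dimension 2}, Calc. Var. Partial Differential Equations 48 (2013), 33--39.

\bibitem[SSA77]{SSA77} R. Schoen, L. Simon, F. J. Almgren, \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. 139 (1977), 217--265.

\bibitem[SnTe24]{SnTe24} S. Snelson, E. V. Teixeira, \emph{Regularity and nondegeneracy for nonlocal Bernoulli problems with variable kernels}, arXiv:2403.11937.

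\bibitem[Vel23]{Vel23} B. Velichkov, \emph{Regularity of the One-phase Free Boundaries}, Lecture Notes of the Unione Matematica Italiana 28, Springer, 2023.

\end{thebibliography}

\end{document}
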